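\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Cat}{\mathscr C}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}
\newcommand{\D}{\mathscr D}
\newcommand{\E}{\mathscr E}
\newcommand{\F}{\mathscr F}
\newcommand{\M}{\mathscr M}
\newcommand{\Nn}{\mathscr N}
\newcommand{\T}{\mathscr T}
\newcommand{\W}{\mathscr W}
\newcommand{\gwr}[1]{\mathbin{\tilde\wr_{#1}}}
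\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Irr}{Irr}

\begin{document}
\title[Composed subfactors and fusion categories]{Composed subfactors and fusion categories with a small generator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L37 (Primary); 18M20 (Secondary)}
\keywords{subfactor, fusion category, Temperley--Lieb category, free product, gluing}

\begin{abstract}
We classify the finite depth compositions of two Jones subfactors, and we describe the unitary fusion categories generated by an object of dimension less than two, in both cases outside an explicit finite list of Dynkin diagrams. For diagrams with an even number of vertices, we also find all compositions of infinite depth. The main tool is an alternative for a class of tensor subcategories: two of them either commute or are free up to invertible objects.
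\end{abstract}

\maketitle
\section*{Introduction}

This article deals with tensor categories that are built from subfactors of small index. Below index four, subfactors are classified by the Dynkin diagrams $A_n$, $D_{2r}$, $E_6$ and $E_8$, see \cite{JMS14}. Two basic questions are left open by this classification.

The first one concerns \emph{compositions}. Given the standard invariants of $N\subset P$ and $P\subset M$, what can the standard invariant of $N\subset M$ be? There is always the tensor product, and there is the free product, which for diagrams of type $A$ gives the Fuss--Catalan algebras of Bisch and Jones \cite{BJ97}. There can be much more. Bisch and Haagerup \cite{BH96} attached a composition of $A_3$ with $D_4$ to every group generated by an element of order two and an element of order three. Their question about $A_3$ and $A_4$ was answered twenty years later by Liu \cite{Liu15}, who found exactly four compositions, and likewise four for $A_4$ and $A_4$. Partial results were obtained independently in \cite{IMP16}. To our knowledge, no other pair has been classified, apart from $A_3$ with $A_3$, where the index is four.

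The second question asks for the unitary fusion categories \emph{generated by an object $X$ of dimension less than two}. Such an object defines a subfactor, whose Dynkin diagram we call the \emph{type} of $X$. But the subfactor only sees the alternating words $X\bar XX\bar X\cdots$. Edie-Michell solved the problem for \emph{normal} objects, meaning that $X\bar X$ generates the adjoint subcategory \cite{EM20}, and he removed this assumption for the single type $A_4$ \cite{EM22}.

Both questions are reminiscent of the gluing procedure studied by Gromada \cite{Gro22} for compact matrix quantum groups, following \cite{TW17}. The \emph{glued version} of a category with two generators $v$ and $z$ is the full subcategory generated by $vz$. Gromada showed that gluing with a free invertible $z$ retains exactly the information carried by the alternating words. He also reversed the procedure: in an \emph{ungluing}, the factors $v$ and $z$ are available separately, and conjugation by $z$ becomes a symmetry. Similarly, a composed subfactor is glued from its two halves, and a category generated by $X$ has to be recovered from its alternating part. We state our answer to the second question in terms of glued versions.

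In both questions, one faces several copies of known categories inside an unknown one. We single out a class of categories, the \emph{large components} (Definition~\ref{D.comp}), whose mutual position can be determined. Let us call $n$ \emph{generic} if $n\in\{6,8\}$ or $10\le n\le\infty$. The even parts of $A_n$ for generic $n$ and of $D_{2r}$ for $r\ge4$ are large components.

\begin{customthm}{A}[Corollary \ref{C.alt}]
Let $\A\ne\B$ be large components of a rigid C*-tensor category. Then exactly one of the following holds.
\begin{enumerate}
\item They commute and generate a simple current quotient of $\A\boxtimes\B$.
\item No alternating product of non-invertible simple objects of $\A$ and $\B$ contains an invertible object.
\end{enumerate}
In a fusion category, only the first case occurs.
\end{customthm}

In the next two theorems, $N\subset P$ and $P\subset M$ have principal graphs $A_m$ and $A_n$, the inclusion $N\subset M$ is irreducible, and we count standard invariants with the intermediate subfactor marked. We regard $\infty$ as even.

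\begin{customthm}{B}[Theorem \ref{T.even}]
If $m,n\ge4$ are even and not both equal to $4$, then the only compositions are the tensor product and the free product. If $m=3$ and $n\ge6$ is even, then there is exactly one more, a wreath product.
\end{customthm}

\begin{customthm}{C}[Theorem \ref{T.finite}]
For finite generic $m$ and $n$, there are exactly two compositions of finite depth if $m$ and $n$ are odd and congruent modulo four, and exactly one otherwise. For $m=3$ and odd $n\ge11$, there are exactly five.
\end{customthm}

The remaining compositions of these diagrams turn out to be amalgamated free products over groups of order at most eight (Theorem~\ref{T.amalgam}).

For the second question, let $\Nn$ be generated by a normal object $v$, and let the generator $z$ of $\Z$ permute the factors of $\Nn^{\boxtimes p}$ cyclically. The \emph{glued wreath product} $\Nn\gwr{p}\Z$ is the subcategory of $\Nn^{\boxtimes p}\rtimes\Z$ generated by $(v\boxtimes1\boxtimes\dots\boxtimes1)z$. We write $\T_n$ for the Temperley--Lieb category of type $A_n$ and $\T_n^0$ for its even part.

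\begin{customthm}{D}[Theorem \ref{T.small} and Corollary \ref{C.small}]
Let $\Cat$ be a unitary fusion category generated by an object $X$ with $1<d(X)<2$, whose type is not among
$$A_3,\ A_4,\ A_5,\ A_7,\ A_9,\ D_4,\ D_6,\ E_6,\ E_8.$$
Then $\Cat$ is a simple current quotient of a glued wreath product $\Nn\gwr{p}\Z$. For type $A_n$, one can take $\Nn=\T_n$, and the following holds.
\begin{enumerate}
\item For even $n$, the categories $\Cat$ are exactly the twists by $3$-cocycles of the crossed products $(\T_n^0)^{\boxtimes p}\rtimes\Z_q$, where $p$ divides $q$.
\item For odd $n$, the category $\Cat$ is a cyclic extension of the quotient of $(\T_n^0)^{\boxtimes p}$ by a binary cyclic code $H\ne\Z_2^p$. The code must be even if $n\equiv3\pmod 4$, and every such code occurs.
\end{enumerate}
\end{customthm}

In particular, Theorem D covers every dimension $2\cos(\pi/h)$ with $h\ge7$ and $h\notin\{8,10,12,30\}$.

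Let us say what we do not prove. Type $A_4$ is treated in \cite{EM22}, but the other eight excluded types remain open. Some exclusions are necessary, since two copies of $\T_4^0$ can generate a fusion category without commuting \cite{IMP16}. We also do not sort the quotients in Theorem D into equivalence classes, nor do we decide which amalgams in Theorem~\ref{T.amalgam} occur.

\section{Preliminaries}

\subsection{Tensor categories}

By a \emph{tensor category}, we mean a rigid C*-tensor category with simple unit. Subcategories are full and closed under direct sums, subobjects, tensor products and conjugates. We write $xy$ for the tensor product, $\bar x$ for the conjugate, $d(x)$ for the dimension, and $y\subset x$ if $y$ is isomorphic to a subobject of $x$. Angle brackets denote generated subcategories. A general reference is \cite{EGNO15}. Every tensor equivalence between unitary fusion categories is isomorphic to a unitary one \cite{Reu23}, so we need not distinguish the two notions.

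Frobenius reciprocity is used throughout, mostly in the form
\begin{equation}\label{eq.frob}
\Mor(ax,bx)\cong\Mor(\bar ba,x\bar x).
\end{equation}
For a subcategory $\A$ and a simple object $x$, let $\A x$ be the set of classes of simple constituents of the objects $ax$, $a\in\A$. These sets partition the simple objects. The sets $x\A$ are defined likewise.

For a non-zero object $X$ of $\Cat$, the functor $Y\mapsto XY$ identifies $\Cat$ with the category of left modules over the algebra $X\bar X$. The functor $Y\mapsto XY\bar X$ identifies $\Cat$ with the tensor category of bimodules $\Bim_\Cat(X\bar X)$.

\subsection{Quotients and extensions}
\label{secc.quot}

A tensor functor $F\colon\W\to\Cat$ is a \emph{simple current quotient} if its image generates $\Cat$ and every simple $y$ with $1\subset F(y)$ is invertible. These objects $y$ form a group $H$, the \emph{kernel}. If $H$ is trivial, then $F$ is an equivalence. For a fusion category $\W$, the quotients with kernel $H$ correspond bijectively to the isomorphism classes of commutative separable algebras in the Drinfeld centre of $\W$ with underlying object $L=\bigoplus_{h\in H}h$. The quotient is the category of $L$-modules \cite{BN11}, and it is unitary if $\W$ is.

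We need the following facts from \cite{ENO10}. In a faithfully graded fusion category, the components $\Cat_i$ are invertible $\Cat_0$-bimodule categories, and $\Cat_i\boxtimes_{\Cat_0}\Cat_j\simeq\Cat_{i+j}$. Every invertible bimodule category $\M$ over a fusion category $\Cat_0$ has finite order. Suppose that this order divides $q$ and that the centre of $\Cat_0$ has no non-trivial invertible object. Then there is a $\Z_q$-graded extension with $\Cat_1=\M$, because $H^4(\Z_q,\C^\times)=0$, and any two differ by a twist with a $3$-cocycle on $\Z_q$. The condition on the centre holds if $\Cat_0$ has neither non-trivial invertible objects nor non-trivial gradings.

\subsection{Categories of types $A$ and $D$}
\label{secc.AD}

We refer to \cite{KO02} for this subsection. Let $\T_n$ be the braided category of $SU(2)$ at level $k=n-1$. Its simple objects $v_0,\dots,v_k$ are self-conjugate and satisfy
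$$v_iv_j\cong v_{|i-j|}\oplus v_{|i-j|+2}\oplus\dots\oplus v_{\min(i+j,\,2k-i-j)},\qquad d(v_j)=\frac{\sin\frac{(j+1)\pi}{n+1}}{\sin\frac{\pi}{n+1}}.$$
By $\T_\infty$ we mean a Temperley--Lieb category with any fixed $d(v_1)\ge2$. The even part $\T_n^0$ is spanned by the $v_j$ with $j$ even. For even $n$, it has no non-trivial invertible object. For odd $n$, it has exactly one, namely $g=v_k$. This object has twist $(-1)^{k/2}$ and satisfies $gv_j\cong v_{k-j}$.

For $n=4r-3$, the object $1\oplus g$ has a unique structure of a separable algebra. It is commutative, and its modules form the category $\D_{2r}$, with even part $\D_{2r}^0$. The simple modules are the free modules on $v_0,\dots,v_{2r-3}$ and the two halves $y_\pm$ of the free module on $v_{2r-2}$. They satisfy
\begin{equation}\label{eq.D}
y_\pm\subset v_4y_\pm.
\end{equation}

If $X$ has type $A_n$, then $\langle X\bar X\rangle$ and $\langle\bar XX\rangle$ are equivalent to $\T_n^0$, with the algebras $X\bar X$ and $\bar XX$ corresponding to $v_1\bar v_1=1\oplus v_2$. The same holds for type $D_{2r}$ and $\D^0_{2r}$, see \cite{JMS14}.

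\begin{lem}
\label{L.rigid}
Let $n=4$ or let $n$ be generic. The object $v_2$ is determined by the fusion rules of $\T_n^0$, and every tensor autoequivalence of $\T_n^0$ is isomorphic to the identity.
\end{lem}
\begin{proof}
The object $v_2$ is the only non-invertible simple $a$ such that $a^2$ contains $a$ and has at most three constituents. The morphisms between its tensor powers are generated by the duality $1\to v_2^2$, its inverse pairing, and the trivalent vertex $1\to v_2^3$. An autoequivalence multiplies the duality by a scalar $\lambda$ and the vertex by a scalar $\mu$. The full contraction of two vertices is a non-zero number, so $\mu^2=\lambda^3$. Rescaling $v_2$ by $\mu/\lambda$ removes both scalars.
\end{proof}

\begin{lem}
\label{L.kernel}
Let $\W$ be a Deligne product of categories $\T^0_{n_i}$ with finite generic $n_i$. A group $H$ of invertible objects is the kernel of a simple current quotient of $\W$ if and only if all its elements have twist one. The quotient is then unique.
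\end{lem}
\begin{proof}
If $a$ is the object $v_2$ of one of the factors, then the objects $ha$, $h\in H$, are pairwise non-isomorphic. These $a$ generate $\W$, so any half-braiding on $L=\bigoplus_{h\in H}h$ preserves the summands. Since $\W$ has no non-trivial grading, the braiding is the only half-braiding on an invertible object. Hence $L$ has to be a commutative separable algebra in the braided category $\W$ itself. Such a structure exists exactly when $\langle H\rangle$ is Tannakian, that is, when the twist is trivial on $H$. It is then the algebra of functions on the dual group.
\end{proof}

\section{Components}

In this section, we work inside a fixed tensor category $\Cat$, which may be infinite.

\subsection{Minimal objects}

A \emph{letter} is a non-invertible simple object. A letter $a$ is \emph{regular} if $1$ is the only invertible constituent of $a\bar a$ and of $\bar aa$. Given a subcategory $\A$, a simple object $x$ is \emph{left $\A$-minimal} if $x\bar x$ contains no letter of $\A$. It is \emph{right $\A$-minimal} if $\bar x$ is left $\A$-minimal. For invertible $h$, the object $x$ is left $\A$-minimal if and only if $xh$ is, and also if and only if $hx$ is left $h\A\bar h$-minimal.

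\begin{defn}
\label{D.comp}
A tensor category $\A$ with at least one letter is a \emph{component} if the following holds.
\begin{enumerate}
\item For every letter $a\in\A$, the object $a\bar a$ generates $\A$.
\item Let $x$ be a left $\A$-minimal object of any tensor category containing $\A$, let $a\in\A$ be a letter, and let $y\subset ax$ be simple. Then $y\bar y$ contains a regular letter of $\A$.
\end{enumerate}
A component is \emph{large} if it has two letters of different dimensions.
\end{defn}

By (1), distinct components in $\Cat$ have no letter in common, and a component has no non-trivial grading. By (2) with $x=1$, every component has a regular letter. If $\A$ has no non-trivial invertible object, then (2) is automatic: the object $ax$ is simple by \eqref{eq.frob}, so $y\bar y\supset a\bar a$.

\begin{prop}
The categories $\T_n^0$ for generic $n$ and $\D_{2r}^0$ for $r\ge4$ are large components. The category $\T_4^0$ is a component.
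\end{prop}
\begin{proof}
For every letter $a$ of $\T_n^0$, the object $a\bar a$ contains the generator $v_2$, which is regular. This proves (1), and it proves (2) whenever $ax$ is simple.

If $ax$ is not simple, then \eqref{eq.frob} shows that $g\subset x\bar x$ and $g\subset\bar aa$. Hence $n=4r-3\ge13$ and $a=v_{2r-2}$. The part of $x\bar x$ in $\T_n^0$ is $1\oplus g$, so the module category generated by $x$ is the category of $(1\oplus g)$-modules. In it, $y$ is one of $y_\pm$. By \eqref{eq.D}, we have $v_4\subset y\bar y$, and $v_4$ is regular because $2r-2\ne4$.

For $r\ge4$, the category $\D_{2r}^0$ has no non-trivial invertible object, and $v_4$ remains simple in it. For every letter $a$, the object $a\bar a$ contains $v_2$ or $v_4$, and each of them generates. Finally, $d(v_2)\ne d(v_4)$ in all cases where largeness is claimed.
\end{proof}

\begin{lem}
\label{L.min}
Let $\A$ be a component, let $x,x'$ be left $\A$-minimal, and let $a,a'\in\A$ be simple.
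\begin{enumerate}
\item If $a$ is a letter, then no constituent of $ax$ is left $\A$-minimal. If $a$ is a regular letter, then $ax$ is simple.
\item If $\A x=\A x'$, then $x'\cong hx$ for an invertible $h\in\A$.
\item If $ax$ and $a'x'$ have a common constituent, then $d(a)=d(a')$.
\end{enumerate}
\end{lem}
\begin{proof}
Item (1) follows from the definition and \eqref{eq.frob}, and (2) follows from (1). In (3), write $x'\cong hx$. Then $\bar aa'h$ and $x\bar x$ have a common constituent $h'$. It lies in $\A$, so it is invertible, and $a'h\cong ah'$.
\end{proof}

The next statement is a relative of Goursat's lemma. It will play the role of the exchange condition in a Coxeter group.

\begin{lem}
\label{L.exchange}
Let $\A,\B$ be components, and let $x$ be left $\A$-minimal and right $\B$-minimal. If some element of $x\B$ is not left $\A$-minimal, then $\A x=x\B$.
\end{lem}
\begin{proof}
If $y\subset xb$ with $b\in\B$, and $a\subset y\bar y$ is simple, then $a\subset xb\bar b\bar x$. Therefore $ax$ has a constituent in $x\B$. We use this observation twice.

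First, by the assumption, there are a letter $a\in\A$ and a simple $y'\subset ax$ with $y'\in x\B$. By Definition~\ref{D.comp}, the object $y'\bar y'$ contains a regular letter $e\in\A$, and hence also $\bar e$. The objects $ex$ and $\bar ex$ are simple, so by the observation they lie in $x\B$.

The class of objects $c\in\A$ such that all constituents of $cx$ lie in $x\B$ is closed under tensor products and subobjects. It contains $e\bar e$, so $\A x\subset x\B$.

Finally, $ex\subset xb$ for a simple $b\in\B$, and $b$ is a letter because $d(e)>1$. So $ex\in\A x$ is not right $\B$-minimal. The mirror image of the argument gives $x\B\subset\A x$.
\end{proof}

\subsection{Commuting components}

We say that components $\A$ and $\B$ \emph{commute} if they are distinct and $ab\cong ba$ for all $a\in\A$, $b\in\B$. We show that such isomorphisms can then be chosen coherently. A \emph{half-braiding} of $y\in\Cat$ with $\A$ is a natural family of isomorphisms $\sigma_a\colon ay\to ya$, $a\in\A$, with $\sigma_{ab}=(\sigma_a\otimes1)(1\otimes\sigma_b)$. Half-braidings can be tensored.

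\begin{lem}
\label{L.unique}
Let $\A$ be a component and $\E$ a subcategory containing no letter of $\A$. If $y,y'\in\E$ have half-braidings $\sigma,\sigma'$ with $\A$, then every morphism $f\colon y\to y'$ intertwines them. In particular, these half-braidings are unique and unitary, and they pass to subobjects.
\end{lem}
\begin{proof}
Take a regular letter $a\in\A$. By \eqref{eq.frob}, tensoring with $a$ or with $\bar a$ is fully faithful on $\E$. So there are $f_1,f_2\colon y\to y'$ with
$$\sigma'_{\bar a}(1\otimes f)=(f_1\otimes1)\sigma_{\bar a},\qquad\sigma'_a(1\otimes f_1)=(f_2\otimes1)\sigma_a.$$
Then $\sigma'_{a\bar a}(1\otimes f)=(f_2\otimes1)\sigma_{a\bar a}$, and restricting to $1\subset a\bar a$ gives $f_2=f$. Since $a\bar a$ generates $\A$, the first claim follows. For unitarity, note that $(\sigma^*)^{-1}$ is also a half-braiding.
\end{proof}

\begin{lem}
\label{L.commute}
Let $\A\ne\B$ be components, and suppose that $\A b=b\A$ for one regular letter $b\in\B$. Then every object of $\B$ has a half-braiding with $\A$. In particular, $\A$ and $\B$ commute.
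\end{lem}
\begin{proof}
The functors $a\mapsto ab$ and $a\mapsto ba$ are fully faithful on $\A$ and have the same essential image. So there are an autoequivalence $\varphi$ of $\A$ and natural isomorphisms $\tau_a\colon ab\to b\varphi(a)$. By full faithfulness, $\varphi$ has a unique tensor structure making $\tau$ multiplicative.

Bending both strands $b$ in $\tau_a^{-1}$ gives a natural multiplicative family $\varphi(a)\bar b\to\bar ba$. For simple $a$, these are non-zero morphisms between simple objects, hence isomorphisms. The composite
$$ab\bar b\to b\varphi(a)\bar b\to b\bar ba$$
is a half-braiding on $b\bar b$. This object generates $\B$, so Lemma~\ref{L.unique} finishes the proof.
\end{proof}

\begin{prop}
\label{P.product}
Let $\A_1,\dots,\A_p$ be pairwise commuting components.
\begin{enumerate}
\item No letter of $\A_i$ lies in the subcategory generated by the other components.
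\item The inclusions extend to a unitary tensor functor $\A_1\boxtimes\dots\boxtimes\A_p\to\Cat$. Any two extensions are related by a unique isomorphism that is the identity on the factors.
\item This functor is a simple current quotient onto $\langle\A_1,\dots,\A_p\rangle$.
\end{enumerate}
\end{prop}
\begin{proof}
We prove (1) by induction on $p$, the case $p=1$ being trivial. Suppose it fails for $i=1$. Then $\A_1\subset\langle\A_2,\dots,\A_p\rangle$. Take a regular letter $a\in\A_1$. By commutativity, $a\subset by$ for simple objects $b\in\A_2$ and $y\in\langle\A_3,\dots,\A_p\rangle$, so $b\subset a\bar y$. By the induction hypothesis, $1$ is the only common constituent of $\bar aa$ and $\bar yy$, so $a\bar y$ is simple. Thus $b\cong a\bar y$ and $a\bar a\subset b\bar b\in\A_2$, which is impossible.

By (1) and Lemmas \ref{L.unique} and~\ref{L.commute}, every object of $\E=\langle\A_2,\dots,\A_p\rangle$ has a unique half-braiding with $\A_1$, compatible with morphisms and tensor products. Such a family is the same as a tensor functor $\A_1\boxtimes\E\to\Cat$ extending the inclusions. So (2) follows by induction.

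For (3), if $1\subset a_1\cdots a_p$ with simple $a_i\in\A_i$, then each $a_i$ lies in the subcategory generated by the other components. It is therefore invertible.
\end{proof}

\subsection{Reduced words}

Fix a set $V$ of components in $\Cat$. We assume that $V$ is invariant under conjugation by the invertible objects of its members, and that at most one member is not large. The set of all large components is an example.

We borrow the terminology of graph products of groups \cite{Gre90}. A \emph{word} is a product $w=a_1\cdots a_\ell$ of letters $a_i\in\A_i\in V$. A \emph{shuffle} is a sequence of exchanges of adjacent letters from commuting components. It does not change the isomorphism class of $w$. A word is \emph{reduced} if no shuffle makes two letters of the same component adjacent. A component $\E\in V$ is \emph{initial} in $w$ if some shuffle of $w$ starts with a letter of $\E$. For reduced $w$ and a letter $e\in\E$, the word $ew$ is reduced if and only if $\E$ is not initial in $w$.

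As in \cite{IMP16}, the proof below takes a shortest unexpected relation and rotates it. The additional point is that Lemma~\ref{L.exchange} lets us change one of its letters while keeping the neighbouring ones fixed.

\begin{thm}
\label{T.words}
Let $x$ be a simple constituent of a reduced word $w$, and let $\E\in V$. Then $x$ is left $\E$-minimal if and only if $\E$ is not initial in $w$. In particular, a non-empty reduced word contains no invertible object.
\end{thm}
\begin{proof}
We use induction on the length $\ell$, the case $\ell=0$ being trivial. Taking conjugates, we also have the right-handed statement for shorter words.

If $\E$ is initial, we can assume $\E=\A_1$. Then $x\subset a_1x'$ for a simple $x'\subset a_2\cdots a_\ell$. By induction, $x'$ is left $\E$-minimal, so $x$ is not.

For the converse, suppose that $(w,x,\E)$ is a counterexample of length $\ell$. So $\E$ is not initial in $w$, and $x$ is not left $\E$-minimal. Choose it with $\E$ large if there is such a counterexample. Put $u=a_1\cdots a_{\ell-1}$, and take a simple $y\subset u$ with $x\subset ya_\ell$. By induction, $y$ is left $\E$-minimal and right $\A_\ell$-minimal. Lemma~\ref{L.exchange} gives
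\begin{equation}\label{eq.pass}
\E y=y\A_\ell.
\end{equation}
For $\ell=1$, this says $\E=\A_1$, a contradiction. So let $\ell\ge2$. If $\E$ commutes with some initial component of $u$, we shuffle $u$ so that this component is $\A_1$.

Now take an \emph{arbitrary} letter $e\in\E$ and a simple $s\subset ey$. By \eqref{eq.pass}, we have $s\subset yc$ for a simple $c\in\A_\ell$. Since $y$ is left $\E$-minimal and $s$ is not, $c$ is a letter. So $s$ is a constituent of both reduced words $eu$ and $uc$. Choose a simple $t$ with
$$t\subset a_2\cdots a_{\ell-1}c,\qquad s\subset a_1t.$$
Then $t$ is left $\A_1$-minimal, whereas $s$ is not.

\emph{Case 1: $\E$ commutes with $\A_1$.} There is a simple $t'\subset ea_2\cdots a_{\ell-1}$ with $s\subset a_1t'$. By induction, $t'$ is left $\A_1$-minimal but not left $\E$-minimal. By Lemma~\ref{L.min}, we have $t\cong ht'$ with $h\in\A_1$ invertible. As $h\E\bar h=\E$, the object $t$ is not left $\E$-minimal either. By induction, $\E$ is initial in $a_2\cdots a_{\ell-1}c$. It is then initial in $w$, a contradiction.

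\emph{Case 2: $\E$ commutes with no initial component of $u$.} Then $\E$ is the only initial component of $eu$. Hence $(eu,s,\A_1)$ is another counterexample of length $\ell$. One of the distinct components $\E$ and $\A_1$ is large, so by our choice $\E$ is large.

Choose a simple $t'$ with
$$t'\subset ea_1\cdots a_{\ell-2},\qquad s\subset t'a_{\ell-1}.$$
By induction, $t'$ is left minimal for every member of $V$ except $\E$, and it is right $\A_{\ell-1}$-minimal. Since $s$ is not left $\A_1$-minimal, Lemma~\ref{L.exchange} gives
$$\A_1t'=t'\A_{\ell-1}.$$
For $\ell=2$, this reads $\A_1e=e\A_1$. Taking $e$ regular, we see from Lemma~\ref{L.commute} that $\E$ commutes with $\A_1$, a contradiction.

Let $\ell\ge3$. We have $\A_1t=\A_1s=\A_1t'$, so $t\cong ht'$ with $h\in\A_1$ invertible. The object $t$ is not left $\A_2$-minimal, so $t'$ is not left $\bar h\A_2h$-minimal. Therefore $\bar h\A_2h=\E$. By induction, we can write $t\subset a_2r$ with $r$ left $\A_2$-minimal, and $t'\subset er'$ with $r'$ left $\E$-minimal. Thus $t'$ is a common constituent of $(\bar ha_2h)(\bar hr)$ and $er'$, where $\bar hr$ is left $\E$-minimal. Lemma~\ref{L.min} yields
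$$d(e)=d(a_2).$$
But $a_2$ was fixed before the arbitrary letter $e\in\E$ was chosen. This contradicts the largeness of $\E$.

The last statement holds because an invertible object is left minimal for every component.
\end{proof}

\begin{cor}
\label{C.alt}
For distinct $\A,\B\in V$, exactly one of the following holds.
\begin{enumerate}
\item They commute, and $\langle\A,\B\rangle$ is a simple current quotient of $\A\boxtimes\B$.
\item No non-empty alternating product of letters of $\A$ and $\B$ contains an invertible object.
\end{enumerate}
In the second case, $\Cat$ is not a fusion category.
\end{cor}
\begin{proof}
If they commute, then Proposition~\ref{P.product} gives (1), and (2) fails since $1\subset ab\bar a\bar b$. Otherwise, alternating words are reduced, and Theorem~\ref{T.words} gives (2). Together with Lemma~\ref{L.min}(1), it also shows inductively that alternating words in regular letters are simple. Their dimensions are unbounded.
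\end{proof}

\section{Composed subfactors}

\subsection{Ungluing a composition}

Let $N\subset P\subset M$ be finite index inclusions of $\mathrm{II}_1$ factors with principal graphs $A_m$ and $A_n$. Consider the bimodules $X_1={}_NL^2(P)_P$ and $X_2={}_PL^2(M)_M$. The standard invariant of $N\subset M$ is generated by the glued bimodule $X_1X_2$. Its ungluing is the category $\Cat$ of $P$--$P$ bimodules generated by
$$\A=\langle\bar X_1X_1\rangle\simeq\T_m^0\qquad\text{and}\qquad\B=\langle X_2\bar X_2\rangle\simeq\T_n^0.$$
The bimodules over $N$ and $M$ are recovered as modules over the algebras $\bar X_1X_1$ and $X_2\bar X_2$. So the standard invariant with the intermediate subfactor marked amounts to $\Cat$ together with the embeddings of $\T_m^0$ and $\T_n^0$. Conversely, every tensor category generated by two such subcategories arises in this way, since it can be realized by bimodules over a $\mathrm{II}_1$ factor \cite{BHP12}.

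The inclusion $N\subset M$ has finite depth if and only if $\Cat$ is a fusion category. It is irreducible if and only if the objects $v_2$ of $\A$ and of $\B$ are non-isomorphic. For the diagrams considered below, this means $\A\ne\B$ by Lemma~\ref{L.rigid}. By a \emph{composition} of $A_m$ and $A_n$, we mean the equivalence class of such data with $\A\ne\B$.

The \emph{tensor product} is $\Cat=\A\boxtimes\B$. In the \emph{free product}, no alternating product of non-trivial simple objects of $\A$ and $\B$ contains $1$. It exists and is unique, and its standard invariant is the Fuss--Catalan one \cite{BJ97,IMP16}.

For $m=3$, the category $\A$ is generated by an invertible object $h$ of order two with trivial associator. As in the $\Z_2$-ungluing of \cite{Gro22}, conjugation by $h$ is a symmetry, and it exchanges $\B$ with $\B'=h\B h$. For $n=4$, this symmetry was used in \cite{IMP16}. The \emph{wreath product} is the composition $\B\wr\Z_2=(\B\boxtimes\B)\rtimes\Z_2$, where $h$ acts by the flip.

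\begin{lem}
\label{L.A3}
Let $m=3$ and let $n$ be generic.
\begin{enumerate}
\item If $\B'=\B$, then either $\Cat=\B$ and $h=g$, or $\Cat$ is the tensor product.
\item If $\B'$ commutes with $\B$, then the embeddings of $\A$ and $\B$ extend uniquely to a simple current quotient $\B\wr\Z_2\to\Cat$. Its kernel is trivial or $\{1,g\boxtimes g\}$.
\end{enumerate}
\end{lem}
\begin{proof}
In (1), Lemma~\ref{L.rigid} provides a half-braiding of $h$ with $\B$. By Lemma~\ref{L.unique}, it defines a tensor functor $\A\boxtimes\B\to\Cat$. This is an equivalence unless $h\in\B$.

In (2), Proposition~\ref{P.product} extends $b\mapsto b$ and $b\mapsto hbh$ to a tensor functor $F\colon\B\boxtimes\B\to\Cat$. By its uniqueness statement, $F$ is $\Z_2$-equivariant for the flip and the conjugation by $h$. So it extends uniquely to the crossed product.

Suppose that $h\subset F(a\boxtimes b)$ with $a,b$ simple. Then $a$ and $b$ are invertible by Theorem~\ref{T.words}, so $h$ normalizes $\B$, contrary to $\B'\ne\B$. Hence the extension is a simple current quotient with the same kernel as $F$. This kernel meets both factors trivially.
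\end{proof}

\subsection{Classification}

\begin{thm}
\label{T.even}
Consider compositions of $A_m$ and $A_n$, where $\infty$ counts as even.
\begin{enumerate}
\item If $m,n\ge4$ are even and not both equal to $4$, then there are exactly two: the tensor product and the free product.
\item If $m=3$ and $n\ge6$ is even, then there are exactly three: the tensor product, the wreath product and the free product.
\end{enumerate}
\end{thm}
\begin{proof}
In (1), neither $\A$ nor $\B$ has a non-trivial invertible object, and at least one of them is large. So Corollary~\ref{C.alt} applies to $V=\{\A,\B\}$. Its two cases are the tensor product and the free product.

In (2), if $\B'$ equals $\B$ or commutes with it, then Lemma~\ref{L.A3} gives the tensor product or the wreath product. Otherwise, take an alternating product of $h$ and letters of $\B$ containing at least one letter. Moving all factors $h$ to the right turns it into a non-empty alternating word in $\B$ and $\B'$, followed by a power of $h$. By Corollary~\ref{C.alt}, it does not contain $1$. So $\Cat$ is the free product.
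\end{proof}

\begin{rem}
The proof of (1) applies to any two distinct subcategories that are not pointed and have no proper non-trivial subcategory, provided one of them is large. They either generate their Deligne product or are free. This includes the even parts of $D_{2r}$, $r\ge4$.
\end{rem}

\begin{thm}
\label{T.finite}
Consider compositions of $A_m$ and $A_n$ of finite depth.
\begin{enumerate}
\item Let $m,n$ be finite and generic. Besides the tensor product, there is one more composition if $m,n$ are odd and $m\equiv n\pmod4$, namely the quotient of $\A\boxtimes\B$ with kernel $\{1,g\boxtimes g\}$. There are no others.
\item Let $m=3$ and let $n\ge11$ be odd. There are exactly five compositions: $\B$ itself, the tensor product, the wreath product, and two quotients of the wreath product with kernel $\{1,g\boxtimes g\}$.
\end{enumerate}
\end{thm}
\begin{proof}
In (1), $\Cat$ is a simple current quotient of $\A\boxtimes\B$ by Corollary~\ref{C.alt}. The kernel meets both factors trivially. So it is trivial, or else $m,n$ are odd and it equals $\{1,g\boxtimes g\}$. The twist of $g\boxtimes g$ is $(-1)^{(m-n)/2}$, so Lemma~\ref{L.kernel} gives the condition for existence, as well as uniqueness. In this quotient, both factors embed fully and have different images.

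In (2), one of the cases of Lemma~\ref{L.A3} occurs, by Corollary~\ref{C.alt}. It remains to count the commutative separable algebras on $1\oplus(g\boxtimes g)$ in the centre of $\B\wr\Z_2$. On $\B\boxtimes\B$, the half-braiding of $g\boxtimes g$ is the braiding. It is invariant under the flip, and it extends to $h$ in exactly two ways, which differ by a sign. Both extensions are invertible central objects of order two with twist one. So each gives exactly one algebra.

In the two quotients, $\A$ and $\B$ embed fully. The resulting compositions are inequivalent, because by Lemma~\ref{L.A3} a composition determines the quotient functor, and hence the central algebra.
\end{proof}

\subsection{Compositions of infinite depth}

Let $n$ be generic, and let $m$ be generic or equal to $3$. Denote by $G$ the group generated by the invertible objects of $\A$ and $\B$. It is generated by at most two involutions. Let $V$ be the set of $G$-conjugates of $\B$ and, if $m\ne3$, of $\A$.

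\begin{lem}
Each member of $V$ commutes with at most one other member.
\end{lem}
\begin{proof}
Suppose first that $|G|\le2$. Then $V$ has at most two members, or it has the form $\{\E,\F,s\F s\}$ with an involution $s\in\E$. In the latter case, $\E$ commutes with neither of the others, since $s$ does not normalize them.

Otherwise, $G$ is dihedral, generated by reflections $s\in\A$ and $s'\in\B$. Each member of $V$ contains exactly one reflection, and the reflections of commuting members commute. If $ss'$ has odd or infinite order, then the centralizer of a reflection $t$ is $\{1,t\}$. So commuting members contain the same reflection, and at most one conjugate of $\A$ and one of $\B$ contain it.

If $ss'$ has even order, let $c$ be the rotation of order two. Now $s$ and $s'$ are not conjugate, and the centralizer of $t$ is $\{1,t,c,tc\}$. So if $t\in\E$, then the members containing $t$ are $\E$ and $c\E c$. Suppose that $\E$ commutes with a member $\F$ containing $tc$. Then both $t$ and $tc$ normalize $\E$ and $\F$, and hence so does $c$. Thus $\E$ and $\F$ are the only members containing $t$ or $tc$. If there is no such $\F$, then $\E$ can only commute with $c\E c$.
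\end{proof}

Hence $V$ splits into \emph{blocks}: the commuting pairs and the remaining single members. There are at most two $G$-orbits of blocks. Choose representatives $K_i$, let $G_i\subset G$ be their stabilizers, and put $\Cat_i=\langle K_i,G_i\rangle$. In the dihedral case, $G_i$ preserves a set of at most two commuting reflections, so $|G_i|\le8$ in all cases. The category $\Cat_i$ is a graded extension of $\langle K_i\rangle$, which is described by Proposition~\ref{P.product}. In particular, it is a fusion category if $m$ and $n$ are finite.

\begin{thm}
\label{T.amalgam}
The category $\Cat$ is the free product of $\langle G\rangle$ with the categories $\Cat_i$, amalgamated over the $\langle G_i\rangle$. That is, these categories generate $\Cat$, and no product
$$g_0c_1g_1\cdots c_\ell g_\ell,\qquad\ell\ge1,$$
contains an invertible object, where $g_j\in G$, each $c_j$ is a letter of some $\Cat_{i_j}$, and $g_j\notin G_{i_j}$ whenever $0<j<\ell$ and $i_j=i_{j+1}$.
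\end{thm}
\begin{proof}
Generation is clear. The invertible objects of the members of $K_i$ lie in $G_i$. So $c_j\subset w_jh_j$, where $h_j\in G_{i_j}$ and $w_j$ is a non-empty product of letters from distinct members of $K_{i_j}$. Move all invertible factors to the right. Then $w_j$ becomes a word in a conjugate of the block $K_{i_j}$, and consecutive blocks are different by the assumption on $g_j$. Members of different blocks do not commute, so the whole word is reduced. Now apply Theorem~\ref{T.words}.
\end{proof}

\section{Fusion categories with a small generator}

In this section, no factorization of the generator is given in advance. We are going to construct one.

\subsection{Glued wreath products}

A \emph{normal pair} $(\Nn,v)$ consists of a fusion category $\Nn$ faithfully graded by a finite cyclic group and a simple object $v$ of degree one such that $v\bar v$ generates the trivial component $\Nn_0$. An example is $(\T_n,v_1)$. For $d(v)<2$, these categories are classified in \cite{EM20}. We do not need a unitary structure on $\Nn$, and $d$ denotes the Frobenius--Perron dimension here.

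\begin{defn}
Let $(\Nn,v)$ be a normal pair and let $p\ge1$. For $a\in\Nn$ and $i\in\Z_p$, write $a^{(i)}$ for the copy of $a$ in the $i$-th factor of $\Nn^{\boxtimes p}$. Form the crossed product $\Nn^{\boxtimes p}\rtimes\Z$, in which the generator $z$ satisfies $a^{(i)}z=za^{(i+1)}$. The \emph{glued wreath product} $\Nn\gwr{p}\Z$ is its subcategory generated by $w=v^{(1)}z$.
\end{defn}

For $p=1$, this is the tensor complexification of \cite{TW17,Gro22}. For type $A_4$, finite wreath products of this kind appear in \cite{EM22}.

The category $\W=\Nn\gwr{p}\Z$ is $\Z$-graded by the power of $z$. This power determines the degree in each factor $\Nn$, and $w^p\bar w^p=(v\bar v)^{\boxtimes p}$. Hence $\W_0=\Nn_0^{\boxtimes p}$. The algebra $w\bar w$ is $(v\bar v)^{(1)}$, and $wy\bar w\mapsto y$ is an equivalence
\begin{equation}\label{eq.shift}
\Bim_{\Nn_0}(v\bar v)\boxtimes\Nn_0^{\boxtimes(p-1)}=\Bim_{\W_0}(w\bar w)\longrightarrow\W_0.
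\end{equation}
It sends the $i$-th factor to the $(i+1)$-th one. For $i=1$, it does so by $\psi\colon va\bar v\mapsto a$, and for $i\ne1$ by the identity.

\begin{lem}
\label{L.extend}
Let $X$ be an object of a fusion category $\Cat$, and let $F_0\colon\W_0\to\Cat$ be a tensor functor with $F_0(w\bar w)\cong X\bar X$ as algebras. Suppose that the induced tensor functor
$$F_0'\colon\W_0\simeq\Bim_{\W_0}(w\bar w)\to\Bim_\Cat(X\bar X)\simeq\Cat$$
is isomorphic to $F_0$. Then $F_0$ extends to a tensor functor $F\colon\W\to\Cat$ with $F(w)\cong X$.
\end{lem}
\begin{proof}
Consider the $\W$--$\Cat$ bimodule category $\M=\bigoplus_{j\in\Z}\M_j$, where $\M_j=\W_j\boxtimes_{\W_0}\Cat$. The functor $y\mapsto wy$ identifies $\W_{-1}$ with the left $w\bar w$-modules in $\W_0$. So $\M_{-1}$ is the category of left $X\bar X$-modules in $\Cat$, which is equivalent to $\Cat$. Under this equivalence, $\bar w\boxtimes1$ corresponds to $\bar X$, and $\W_0$ acts through $F_0'$.

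The assumption therefore gives an equivalence $S\colon\M_0\to\M_{-1}$ of $\W_0$--$\Cat$ bimodule categories with $S(\bar X)\cong\bar w\boxtimes1$. The formula $S(y\boxtimes c)=y\,S(c)$ extends it to a $\W$--$\Cat$ bimodule functor on $\M$. It maps each $\M_j$ equivalently to $\M_{j-1}$, because $\W_j\boxtimes_{\W_0}\W_{-1}\simeq\W_{j-1}$.

Now consider the category of sequences $(m_j)_{j\in\Z}$ with $m_j\in\M_j$ and with given isomorphisms $S(m_j)\cong m_{j-1}$. It is a $\W$--$\Cat$ bimodule category, and $(m_j)\mapsto m_0$ identifies it with $\Cat$ as a $\W_0$--$\Cat$ bimodule category. The right module endofunctors of $\Cat$ form the tensor category $\Cat$. So the left action of $\W$ is a tensor functor $F\colon\W\to\Cat$ extending $F_0$. Applying $\bar w$ to the sequence with $m_0=1$ gives $S(F(\bar w))\cong\bar w\boxtimes1$. Thus $F(\bar w)\cong\bar X$.
\end{proof}

\subsection{Ungluing the generator}

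Any fusion category that is a simple current quotient of $\Nn\gwr{p}\Z$ is generated by the image of $w$, which has dimension $d(v)$. We prove the converse.

\begin{thm}
\label{T.small}
Let $\Cat$ be a unitary fusion category generated by an object $X$ of type $A_n$ with $n$ generic, or of type $D_{2r}$ with $r\ge4$. Then there are a normal pair $(\Nn,v)$ with $\Nn_0\simeq\langle X\bar X\rangle$, a number $p$, and a simple current quotient
$$F\colon\Nn\gwr{p}\Z\to\Cat,\qquad F(v^{(1)}z)\cong X.$$
For type $A_n$, one can take $(\Nn,v)=(\T_n,v_1)$.
\end{thm}
\begin{proof}
Put $Q=X\bar X$ and $\A_1=\langle Q\rangle$. Let $V$ be the finite set of all large components of $\Cat$. They commute pairwise by Corollary~\ref{C.alt}.

\emph{Step 1: $X$ permutes $V$.} For each $\E\in V$, we construct $\E'\in V$ with $\E X=X\E'$. For $\E=\A_1$, take $\E'=\langle\bar XX\rangle$. The equivalence $\Bim_\Cat(Q)\simeq\Cat$ restricts to an equivalence $\theta_1\colon\Bim_{\A_1}(Q)\to\A_1'$.

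Let $\E\ne\A_1$. The functor $\A_1\boxtimes\E\to\Cat$ of Proposition~\ref{P.product} makes $e\mapsto Qe$ a unitary tensor functor $\theta_\E\colon\E\to\Bim_\Cat(Q)\simeq\Cat$. It satisfies $X\theta_\E(e)\cong eX$. The non-trivial constituent of $Q$ is a letter of $\A_1$. So by \eqref{eq.frob}, the objects $eX$ with $e\in\Irr\E$ are simple and pairwise non-isomorphic. Hence $\theta_\E$ is fully faithful, and we let $\E'$ be its image.

The map $\E\mapsto\E'$ is injective. Indeed, suppose that $\E X=\F X$ with $\E\ne\F$ and, say, $\E\ne\A_1$. Multiplying by $\bar X$ gives $\E\subset\langle\F,\A_1\rangle$, contrary to Proposition~\ref{P.product}(1).

So the map is a permutation. Let $\A_1,\dots,\A_p$ be the cycle through $\A_1$, with $\A_{p+1}=\A_1$. For $2\le i\le p$, write $\theta_i=\theta_{\A_i}\colon\A_i\to\A_{i+1}$.

\emph{Step 2: the normal pair.} Consider the tensor equivalence
$$\theta=\theta_p\cdots\theta_2\theta_1\colon\Bim_{\A_1}(Q)\to\A_1.$$
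We need a normal pair with $\Nn_0=\A_1$, $v\bar v\cong Q$ and $\psi\cong\theta$. For type $A_n$, the pair $(\T_n,v_1)$ works by Lemma~\ref{L.rigid}. For type $D_{2r}$, the equivalence $\theta$ turns the right $Q$-modules in $\A_1$ into an invertible $\A_1$-bimodule category. By Section~\ref{secc.quot}, this is the component of degree one in a cyclic extension $\Nn$ of $\A_1$. We take for $v$ the module $Q$.

\emph{Step 3: the functor.} Put $\W=\Nn\gwr{p}\Z$. For $2\le i\le p$, identify $\A_i$ with $\Nn_0$ by $\theta_p\cdots\theta_i$. Then $\theta_1$ becomes $\psi$, and the other $\theta_i$ become identities. Proposition~\ref{P.product} gives a tensor functor
$$F_0\colon\W_0=\A_1\boxtimes\dots\boxtimes\A_p\to\Cat,\qquad F_0(w\bar w)=Q.$$
The induced functor on $Q$-bimodules restricts to $\theta_i$ on the $i$-th factor. Comparing with \eqref{eq.shift}, we see that $F_0'$ and $F_0$ are isomorphic on every factor of $\W_0$. By Proposition~\ref{P.product}(2), they are isomorphic. Lemma~\ref{L.extend} now gives $F\colon\W\to\Cat$, whose image generates $\Cat$.

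\emph{Step 4: the kernel.} We know that $F_0$ is a simple current quotient onto $\Cat_0=\langle\A_1,\dots,\A_p\rangle$. Let $H$ be its kernel. Take a simple $y\in\W_j$ with $1\subset F(y)$. We have to show that $y$ is invertible.

First, $F(y)\subset F(y\bar y)$ lies in $\Cat_0$. It has dimension $d(y)$, because $F_0$ preserves the dimension of $y\bar y$. In the Grothendieck ring, put $R_i=\sum_{x\in\Irr\W_i}d(x)x$, so that $yR_0=d(y)R_j$. The element $F(R_0)$ is a multiple of the regular element of $\Cat_0$ \cite[Section 6.2]{EGNO15}, so multiplication by $F(y)$ scales it by $d(y)$. Hence $F(R_j)=F(R_0)$.

Compare the coefficients of $1$. On the right, we get $|H|$. On the left, each object in the $H$-orbit of $y$ contributes at least $d(y)$. So
$$d(y)\le|\{h\in H\mid hy\cong y\}|.$$
If $H$ is trivial, we are done. Otherwise, $\Nn=\T_n$ with odd $n\ge11$, and $y=(v_{i_1}\boxtimes\dots\boxtimes v_{i_p})z^j$. Let $s$ be the number of indices equal to $(n-1)/2$. The stabilizer of $y$ has order at most $2^s$, whereas $d(v_{(n-1)/2})=1/\sin\frac\pi{n+1}>2$. Hence $s=0$ and $d(y)=1$.
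\end{proof}

\begin{cor}
\label{C.small}
In Theorem~\ref{T.small}, the category $\Cat$ is a $\Z_q$-graded extension of $\Cat_0$ for some $q$, with $X$ in degree one. Moreover, the following holds.
\begin{enumerate}
\item For type $A_n$ with $n$ even, $p$ divides $q$, and $\Cat$ is a twist of the crossed product $(\T_n^0)^{\boxtimes p}\rtimes\Z_q$ by a $3$-cocycle on $\Z_q$. Here $\Z_q$ acts by the cyclic shift. All these categories occur.
\item For type $A_n$ with $n$ odd, $\Cat_0$ is the quotient of $(\T_n^0)^{\boxtimes p}$ by a shift-invariant proper subgroup $H\subset\Z_2^p$, that is, by a binary cyclic code. If $n\equiv3\pmod4$, then all words of $H$ have even weight. All such codes occur.
\item For type $D_{2r}$, we have $\Cat_0\simeq(\D_{2r}^0)^{\boxtimes p}$. The data $(\Nn,v)$, $p$, $q$ determine $\Cat$ up to a twist by a $3$-cocycle on $\Z_q$.
\end{enumerate}
\end{cor}
\begin{proof}
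The degrees of the elements of the kernel of $F$ form a subgroup $q\Z$. Images of homogeneous objects can have a common constituent only if their degrees agree modulo $q$. Since $\Cat$ is finite, $q\ne0$. Multiplication by an element of the kernel of degree $q$ identifies $\W_j$ with $\W_{j+q}$. This gives the grading.

In (1) and (3), the category $\W_0$ has no non-trivial invertible object. So $F$ identifies $\W_0$ with $\Cat_0$, and the bimodule category $\W_1$ with $\Cat_1$. Thus (3) follows from Section~\ref{secc.quot}.

In (1), we have $w\cong v_{n-2}^{(1)}u$, where $v_{n-2}^{(1)}\in\W_0$ and $u=v_{n-1}^{(1)}z\in\W_1$ is invertible. Conjugation by $u$ is the cyclic shift of $\W_0$. The invertible object $F(u)^q$ of $\Cat_0$ is trivial, so $p$ divides $q$. Hence $\Cat$ and the crossed product have the same component of degree one, and they differ by a $3$-cocycle. Conversely, any such twist is unitary, and it is generated by the product of $v_{n-2}^{(1)}$ with the generator of $\Z_q$. This object has type $A_n$.

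In (2), the subgroup $H$ is proper because $\A_1$ embeds fully. If $h'$ is the shift of $h\in H$, then $hw\cong wh'$, so $X\cong XF(h')$. Thus $F(h')\subset\bar XX$, which forces $h'\in H$. The condition on the weights is Lemma~\ref{L.kernel}.

Conversely, let $H$ be such a code. Then $L=\bigoplus_{h\in H}h$ is a commutative separable algebra in $\T_n^{\boxtimes p}$, uniquely up to isomorphism. Choose an algebra isomorphism between $L$ and its shift. Its $p$-th iterate is an automorphism of $L$, hence a character of $H$, so its $2p$-th iterate is trivial. Together with the braiding, it makes $L$ a commutative algebra in the centre of $\T_n^{\boxtimes p}\rtimes\Z_{2p}$.

Let $X$ be the image of $v_1^{(1)}z$ in the corresponding quotient. A proper cyclic code contains no word of weight one, so $X$ has type $A_n$. The category $\langle X\rangle$ is graded by $\Z_{2p}$, and its trivial component is the quotient of $(\T_n^0)^{\boxtimes p}$ with kernel $H$.
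\end{proof}

\begin{thebibliography}{EGNO15}

\bibitem[BH96]{BH96} D.~Bisch and U.~Haagerup, Composition of subfactors: new examples of infinite depth subfactors, \emph{Ann. Sci. \'Ecole Norm. Sup.} 29 (1996).

\bibitem[BJ97]{BJ97} D.~Bisch and V.~F.~R. Jones, Algebras associated to intermediate subfactors, \emph{Invent. Math.} 128 (1997).

\bibitem[BHP12]{BHP12} A.~Brothier, M.~Hartglass and D.~Penneys, Rigid C*-tensor categories of bimodules over interpolated free group factors, \emph{J. Math. Phys.} 53 (2012).

\bibitem[BN11]{BN11} A.~Brugui\`eres and S.~Natale, Exact sequences of tensor categories, \emph{Int. Math. Res. Not.} (2011).

\bibitem[EM20]{EM20} C.~Edie-Michell, Classifying fusion categories $\otimes$-generated by small normal objects, \emph{Selecta Math.} 26 (2020).

\bibitem[EM22]{EM22} C.~Edie-Michell, A complete classification of unitary fusion categories $\otimes$-generated by an object of dimension $\frac{1+\sqrt5}{2}$, \emph{Int. Math. Res. Not.} (2022).

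\bibitem[EGNO15]{EGNO15} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Mathematical Surveys and Monographs 205, American Mathematical Society, 2015.

\bibitem[ENO10]{ENO10} P.~Etingof, D.~Nikshych and V.~Ostrik, Fusion categories and homotopy theory, \emph{Quantum Topol.} 1 (2010).

\bibitem[Gre90]{Gre90} E.~R. Green, \emph{Graph products of groups}, PhD thesis, University of Leeds, 1990.

\bibitem[Gro22]{Gro22} D.~Gromada, Gluing compact matrix quantum groups, \emph{Algebr. Represent. Theory} 25 (2022).

\bibitem[IMP16]{IMP16} M.~Izumi, S.~Morrison and D.~Penneys, Quotients of $A_2*T_2$, \emph{Canad. J. Math.} 68 (2016).

\bibitem[JMS14]{JMS14} V.~F.~R. Jones, S.~Morrison and N.~Snyder, The classification of subfactors of index at most 5, \emph{Bull. Amer. Math. Soc.} 51 (2014).

\bibitem[KO02]{KO02} A.~Kirillov, Jr. and V.~Ostrik, On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories, \emph{Adv. Math.} 171 (2002).

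\bibitem[Liu15]{Liu15} Z.~Liu, Composed inclusions of $A_3$ and $A_4$ subfactors, \emph{Adv. Math.} 279 (2015).

\bibitem[Reu23]{Reu23} D.~Reutter, Uniqueness of unitary structure for unitarizable fusion categories, \emph{Comm. Math. Phys.} 397 (2023).

\bibitem[TW17]{TW17} P.~Tarrago and M.~Weber, Unitary easy quantum groups: the free case and the group case, \emph{Int. Math. Res. Not.} (2017).

\end{thebibliography}
\end{document}
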